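# Mixing time of Metropolis chains with Ewens weights on arbitrary networks of transpositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random transposition Metropolis chain for the Ewens weight $\alpha^{\ell(\sigma)}$ when only transpositions within the blocks of a given partition are allowed. We prove that it mixes in polynomial time, for every partition and every starting permutation, if and only if $\alpha\le 2$. The upper bound comes from a Poincaré inequality for the loop model of weight $\alpha$ on an arbitrary 4-regular graph with arbitrary nonnegative vertex weights. As a consequence, the random-cluster dynamics has polynomial relaxation time on every planar graph, at every temperature, for all $0<q\le 4$. This includes the critical point of the square lattice. We also obtain a fully polynomial randomized approximation scheme for the ferromagnetic three- and four-state Potts models on planar graphs.

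## 1. Introduction

The Ewens distribution gives a permutation $\sigma$ a probability proportional to $\alpha^{\ell(\sigma)}$, where $\ell(\sigma)$ is its number of cycles. A transposition either splits one cycle or merges two, so the Metropolis rule for this distribution is very simple. Hanlon [15] diagonalized the resulting walk on cycle types by Jack polynomials, and Diaconis and Hanlon [7] began the study of its convergence. Jiang [18] proved cutoff from the identity at a time of order $N\log N$ on $S_N$, for each fixed $\alpha\ne1$.

That analysis requires every transposition to be available. Suppose instead that the letters are divided into blocks, and that two letters may be exchanged only if they share a block. The acceptance rule is unchanged, but the chain now lives on a coset of a Young subgroup, and conjugation invariance is lost.

This family is very rich. With blocks of size two it is a model of loops on a 4-regular graph, each loop having weight $\alpha$. Allowing weights at the vertices, one obtains the random-cluster model with $q=\alpha^2$ on any planar graph [4]. One also obtains the discrete-time loop representations of the quantum Heisenberg models [1, 22, 23], whose local dynamics was considered in [13].

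Convergence is known in special cases. The random-cluster model can be sampled efficiently on all graphs when $q\le1$ [2] and when $q=2$ [14, 16]. For $q>2$ its partition function on general graphs is #BIS-hard to approximate [12]. On the square lattice, with $q>1$, the dynamics is fast away from the critical point [5].

At the critical point of the $L\times L$ torus, the relaxation time has been expected to be polynomial for $q\le4$ and exponential for $q>4$. Gheissari and Lubetzky proved a polynomial bound for $q=3$ [10], and the bound $L^{O(\log L)}$ for $1<q\le4$ [11]. The exponential lower bound follows from [10] and [8]. We know of no earlier polynomial bound at criticality for $q\in(1,4]\setminus\{2,3\}$, nor one for these $q$, or for $q=3$, that holds on all planar graphs.

In this paper we prove a polynomial bound for the whole family whenever $\alpha\le2$. It needs no planarity, bounded geometry or decay of correlations, and it is uniform in the vertex weights. The value $2$ cannot be improved.

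The proof starts from the martingale decomposition of the variance, as in [20]. We then correct an imbalance one coordinate at a time, and control the corrections by a quadratic form whose cross terms cancel. This scheme is adapted from the transport argument for common bases of two matroids in [21], where the sign of the form comes from log-concave polynomials. The new ingredient is the kernel (4.2). It is defined by a pair of open trails, exists for real loop weights, and has the required sign for $\alpha\le2$. The upper bound is proved in full here and uses no result of [21].

The Appendix derives the consequences for approximate counting.

## 2. Metropolis walk on a network of transpositions

Throughout, $\alpha>0$ and $\kappa=\max(\alpha,\alpha^{-1})$. The relaxation time $t_{\rm rel}$ of a reversible chain is the inverse of its spectral gap.

Fix a partition of $\{1,\dots,N\}$ into blocks and a permutation $\sigma_0\in S_N$. Let $W$ be the group of permutations preserving every block. Let $\mathcal T$ be the set of transpositions in $W$, and suppose $n=|\mathcal T|\ge1$. The lazy Metropolis chain on the coset $\sigma_0W$ is
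$$
P(\sigma,\sigma\tau)=\frac1{2n}\min\bigl(1,\alpha^{\ell(\sigma\tau)-\ell(\sigma)}\bigr),\qquad \tau\in\mathcal T,
$$
with the remaining probability assigned to holding. It is reversible for $\pi(\sigma)\propto\alpha^{\ell(\sigma)}$ on $\sigma_0W$. With one block, it is the lazy version of the chain in [18], whose parameter $\theta$ is our $1/\alpha$.

**Theorem 2.1.**

(i) *Let $0<\alpha\le2$. For every $N$, every partition and every $\sigma_0$,*
$$t_{\rm rel}\le 8\kappa^5n^4.$$
*Moreover $\|P^t_\sigma-\pi\|_{\rm TV}\le\varepsilon$ for every starting point $\sigma$, once $t\ge 8\kappa^5n^4\bigl(n\log(2\kappa)+\log(1/\varepsilon)\bigr)$.*

(ii) *Let $\alpha>2$. There is $c>0$ such that, for every large $L$, some coset with $N=4L^2$ and all blocks of size two has $t_{\rm rel}\ge e^{cL}$.*

We obtain part (i) from a more general inequality.

**Definition.** A *network* is a 4-regular multigraph, with self-loops allowed. Its vertices $1,\dots,n$ are called *switches* and its edges are called *wires*. Each switch has four *ends*. A *state* of the switch is one of the three ways of joining these ends in pairs, and the two pairs are its *passages*.

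A configuration $s=(s_1,\dots,s_n)$ of states assembles the wires and passages into disjoint closed curves, called *loops*. Let $\ell(s)$ be their number. Give each switch $k$ a probability vector $\nu_k$ on its three states, with zero entries allowed. The *network measure* is
$$
\mu(s)=\frac1Z\,\alpha^{\ell(s)}\nu(s),\qquad \nu(s)=\prod_{k=1}^n\nu_k(s_k).
$$
For a real function $F$ put
$$
\mathcal E_k(F)=\mathbb E\bigl[\operatorname{Var}(F\mid s_j,\ j\ne k)\bigr],\qquad \mathcal E(F)=\sum_{k=1}^n\mathcal E_k(F).
$$
The heat-bath chain resamples a uniformly chosen switch from its conditional law. Its Dirichlet form is $\mathcal E/n$.

**Theorem 2.2.** *Let $0<\alpha\le2$. For every network measure and every $F$,*
$$
\operatorname{Var}(F)\le 8\kappa^4n^2\,\mathcal E(F).
$$
*Thus the heat-bath chain has $t_{\rm rel}\le8\kappa^4n^3$.*

The random-cluster measure of a graph $G=(V,E)$ gives $A\subseteq E$ the weight
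$$q^{k(A)}\prod_{e\in A}p_e\prod_{e\notin A}(1-p_e),$$
where $k(A)$ is the number of components of $(V,A)$.

**Corollary 2.3.** *Let $G$ have $m$ edges and be embedded in an orientable surface of genus $g$. Let $0<q\le4$, let the $p_e\in(0,1)$ be arbitrary, and put $\kappa=\max(q^{1/2},q^{-1/2})$. The single-edge heat-bath chain for the random-cluster measure has*
$$t_{\rm rel}\le8\kappa^{4+2g}m^3.$$
*In particular, $t_{\rm rel}\le128\,m^3$ on every planar graph when $1\le q\le4$.*

**Corollary 2.4.** *There is a fully polynomial randomized approximation scheme for each of the following, all parameters being rational:*

(a) *the partition function $Z$ of a network, for fixed $0<\alpha\le2$;*

(b) *the random-cluster partition function of a planar graph, for fixed $0<q\le4$;*

(c) *the number of Eulerian circuits of an undirected graph.*

Part (b) covers the ferromagnetic three- and four-state Potts models with arbitrary couplings. It also covers the Tutte polynomial of planar graphs at the points $x,y>1$ with $(x-1)(y-1)\le4$.

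**Remark.** (1) On the $L\times L$ torus, with each edge updated at rate one, Corollary 2.3 gives relaxation time $O(L^4)$ for every $p$ and every fixed $q\le4$. The same holds on a box with free or wired boundary, since both graphs are planar.

(2) Ullrich [24] proved that the Swendsen–Wang dynamics has spectral gap at least that of the single-bond dynamics. Its relaxation time is therefore polynomial on every planar graph, at every temperature, for $q=3$ and $q=4$.

(3) At $\alpha=2$, orienting the loops gives the six-vertex model with any three weights satisfying the triangle inequalities. The algorithm of [6] requires these inequalities for the squared weights. Approximate counting of Eulerian circuits is discussed as an open problem in [9]. These two counting problems have descriptions by stable polynomials and may be accessible to the methods of [21], so we claim no priority for them.

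(4) We do not expect the exponents to be optimal. For a single block, Theorem 2.1 is much weaker than the cutoff theorem of [18].

Sections 3–5 prove the upper bounds, and Section 6 proves Theorem 2.1(ii).

## 3. Preliminaries on $\mathcal L^2$ mixing time

For a reversible chain with Dirichlet form $\mathcal D$, the relaxation time is the least constant $C$ such that $\operatorname{Var}(f)\le C\,\mathcal D(f)$ for all $f$. If all eigenvalues are nonnegative, as for lazy chains and heat-bath chains, then
$$
\|P^t_x-\pi\|_{\rm TV}\le\tfrac12\,\pi(x)^{-1/2}e^{-t/t_{\rm rel}}. \tag{3.1}
$$
See [19], Chapters 12 and 13.

**Lemma 3.1.** *Let $\mu,\mu'$ be probability measures on the same finite product space, with $a\mu\le\mu'\le b\mu$ and $a>0$. Their best constants in the inequality $\operatorname{Var}(F)\le C\mathcal E(F)$ differ by a factor of at most $b/a$.*

*Proof.* The variance is the minimum of $\mathbb E(F-G)^2$ over constants $G$. The quantity $\mathcal E_k(F)$ is its minimum over functions $G$ that do not depend on $s_k$. Changing the measure multiplies each minimum by a number in $[a,b]$. ∎

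We use two elementary properties of network measures.

First, conditioning on the state of a switch amounts to replacing $\nu_k$ by a point mass. So every such conditional law is again a network measure.

Second, fix all states except $s_k$ and erase the passages of $k$. Its four ends are then joined in pairs by two *arcs* running through the rest of the network. In exactly one state of $k$, the arcs close into two separate loops. In the other two states they form a single loop.

## 4. Results on loops and trails

Fix two distinct wires, and let $\chi$ be the indicator that they lie on the same loop. Choose a point $x$ on the first wire, and let $\gamma$ be the loop through $x$. Place a mark $x_{-1}\ne x$ on the first wire and a mark $x_0$ on the second. The indices $-1,0$ will refer to the marks, and $1,\dots,n$ to the switches.

Let $X$ be a loop, a piece of a loop, or a union of these. For a switch $k$, let $N_k(X)$ be the number of its passages contained in $X$. For a mark, let $N_i(X)=\mathbf 1\{x_i\in X\}$. Define
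$$
\varphi_i(X)=\begin{cases}0,&N_i(X)=0,\\ 1,&N_i(X)=1,\\ \alpha,&N_i(X)=2.\end{cases}
$$
In particular, $\varphi_{-1}(\gamma)=1$ and $\varphi_0(\gamma)=\chi$.

**Lemma 4.1.** *For every switch $k$, the function $\alpha^{\ell}\varphi_k(\gamma)$ does not depend on $s_k$.*

*Proof.* Erase the passages of $k$. If $x$ is on neither arc, then $\varphi_k(\gamma)=0$ in all three states. Otherwise $N_k(\gamma)=1$ in the state that keeps the arcs separate. In each of the other two states, $N_k(\gamma)=2$ and there is one loop fewer. ∎

**Lemma 4.2.** *Suppose that $\gamma$ visits the switch $k$ in no configuration of positive weight. Then $\gamma$, regarded as a set of wires, is independent of $s_k$.*

*Proof.* Call a switch $j$ *active* if $\nu_j$ is not a point mass. Let $R$ be the set of wires that lie on $\gamma$ in at least one configuration of positive weight.

If $\gamma$ uses just one passage of an active switch, then changing that switch makes $\gamma$ use both passages. Hence an active switch has all four of its ends on $R$, or none. Each passage of an inactive switch has both of its ends on $R$, or neither.

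Thus every loop lies in $R$ or in its complement. The loops in $R$ are determined by the active switches with ends on $R$. The other loops are determined by the remaining active switches. The weight factorizes over these two groups, and $k$ is either inactive or in the second group. ∎

Now choose a point $y$ on any wire, distinct from $x,x_{-1},x_0$, and cut the wires at $x$ and $y$. This creates four loose ends, which are joined by two open *trails* $I$ and $J$. If $y\in\gamma$, then $I\cup J=\gamma$. If $y\notin\gamma$, then one of the trails is $\gamma$. Let $\ell'$ count the loops through neither $x$ nor $y$, so that $\ell-\ell'\in\{1,2\}$.

Call a switch *shared* if it has one passage on each trail, and let $\Sigma$ be the set of shared switches. For every index $i$,
$$
\begin{aligned}
\varphi_i(I)\varphi_i(J)&=\mathbf 1\{i\in\Sigma\},\\
\varphi_i(I\cup J)&=\varphi_i(I)+\varphi_i(J)-(2-\alpha)\mathbf 1\{i\in\Sigma\}.
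\end{aligned}\tag{4.1}
$$
For distinct indices $i,j$, define
$$
Q_{ij}=\varphi_i(I)\varphi_j(J)+\varphi_i(J)\varphi_j(I)-(2-\alpha)\,\mathbf 1\{i\in\Sigma,\ j\in\Sigma\}. \tag{4.2}
$$
This is symmetric in $i,j$, and does not depend on which trail is called $I$.

**Lemma 4.3.** *For every switch $k$ and every index $i\ne k$, the function $\alpha^{\ell'}Q_{ik}$ does not depend on $s_k$.*

*Proof.* Erase the passages of $k$. Each of its ends leads either to another end of $k$ or to a loose end. The number that lead to loose ends is zero, two or four.

*Zero.* Neither trail visits $k$ in any state, so $Q_{ik}=0$.

*Two.* One trail, say $J$, avoids $k$ and is the same in all three states. The switch $k$ is not shared, so $Q_{ik}=\varphi_k(I)\varphi_i(J)$. The other two ends of $k$ are joined by an arc. In one state this arc closes into a loop, and $\varphi_k(I)=1$. In the other two states it becomes part of $I$; then $\varphi_k(I)=\alpha$ and $\ell'$ is smaller by one. So $\alpha^{\ell'}Q_{ik}$ is the same in all three states.

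*Four.* The switch $k$ is shared in every state. By (4.1),
$$
Q_{ik}=\varphi_i(I)+\varphi_i(J)-(2-\alpha)\mathbf 1\{i\in\Sigma\}=\varphi_i(I\cup J).
$$
Changing $s_k$ only reconnects the same four pieces of trail. It changes neither $N_i(I\cup J)$ nor $\ell'$. ∎

The next lemma is the only step of the upper bound that needs $\alpha\le2$.

**Lemma 4.4.** *Let $0<\alpha\le2$, and fix a configuration. If real numbers $h_{-1},\dots,h_n$ satisfy $\sum_ih_i\varphi_i(\gamma)=0$, then*
$$
\sum_{i\ne j}h_ih_jQ_{ij}\le-\alpha\sum_{k\in\Sigma}h_k^2 .
$$

*Proof.* Put
$$
X=\sum_ih_i\varphi_i(I),\qquad Y=\sum_ih_i\varphi_i(J),\qquad B_1=\sum_{k\in\Sigma}h_k,\qquad B_2=\sum_{k\in\Sigma}h_k^2 .
$$
By (4.1) and (4.2),
$$
\begin{aligned}
\sum_{i\ne j}h_ih_jQ_{ij}&=2XY-2B_2-(2-\alpha)(B_1^2-B_2)\\
&=2XY-(2-\alpha)B_1^2-\alpha B_2 .
\end{aligned}
$$
It remains to show that $2XY\le(2-\alpha)B_1^2$.

If $y\notin\gamma$, one trail equals $\gamma$. The hypothesis gives $XY=0$, which suffices because $\alpha\le2$.

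If $y\in\gamma$, the hypothesis and (4.1) give $X+Y=(2-\alpha)B_1$. Since $0\le2-\alpha\le2$,
$$
2XY\le\tfrac12(X+Y)^2=\tfrac12(2-\alpha)^2B_1^2\le(2-\alpha)B_1^2 .\qquad∎
$$

## 5. Mixing time upper bound

In this section $0<\alpha\le2$. The main estimate concerns the connection event.

**Proposition 5.1.** *For every network measure, every pair of wires and every $F$,*
$$
\operatorname{Cov}(F,\chi)^2\le4\kappa^2n\,\mathcal E(F).
$$

*Proof.* If the two wires coincide, $\chi$ is constant. Otherwise use the notation of Section 4, and write $\varphi_i$ for $\varphi_i(\gamma)$. All functions are considered on the support of $\mu$.

*Step 1: a decomposition of $\chi$.* Put $h_{-1}=-\mathbb E\chi$ and $h_0=1$. We construct functions $h_k=h_k(s_1,\dots,s_k)$, for $1\le k\le n$, such that
$$
\sum_a\nu_k(a)\,h_k(s_1,\dots,s_{k-1},a)=0 \tag{5.1}
$$
and
$$
\sum_{i=-1}^nh_i\varphi_i=0\quad\text{in every configuration.} \tag{5.2}
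$$

Let $\mathcal F_k$ be generated by $s_1,\dots,s_k$, and put $D_k=\sum_{i\le k}h_i\varphi_i$. We maintain the property $\mathbb E[D_k\mid\mathcal F_k]=0$. It holds for $k=0$, since $D_0=\chi-\mathbb E\chi$.

Suppose it holds for $k-1$. Fix $s_1,\dots,s_{k-1}$, and let $\mathbb E'$ denote the corresponding conditional expectation. Put $z=\mathbb E'\varphi_k$. By Lemma 4.1,
$$
\mathbb E'\bigl[\varphi_k\mathbf 1\{s_k=a\}\bigr]=\nu_k(a)\,z .
$$
If $z>0$, define, for each $a$ with $\nu_k(a)>0$,
$$
h_k(s_1,\dots,s_{k-1},a)=-\frac{\mathbb E'\bigl[D_{k-1}\mathbf 1\{s_k=a\}\bigr]}{\nu_k(a)\,z}.
$$
Then $\mathbb E'[D_k\mathbf 1\{s_k=a\}]=0$ for every $a$. Also (5.1) follows from $\mathbb E'D_{k-1}=0$.

If $z=0$, put $h_k=0$. Under the conditional measure, $D_{k-1}$ is a function of $\gamma$. It is independent of $s_k$ by Lemma 4.2, so again $\mathbb E'[D_k\mathbf 1\{s_k=a\}]=0$ for every $a$.

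This completes the induction. At $k=n$ it gives $D_n=0$, which is (5.2).

*Step 2: the size of the coefficients.* We claim that
$$
\mathbb E\bigl[h_k^2\varphi_k^2\bigr]\le4\kappa^2,\qquad 1\le k\le n. \tag{5.3}
$$
Fix a second cut point $y$, and put $w(s)=\nu(s)\alpha^{\ell'(s)}$. For $k\ge1$ and $i<k$,
$$
\sum_sw(s)\,h_ih_kQ_{ik}=0 . \tag{5.4}
$$
To see this, sum first over $s_k$. The coefficient $h_i$ does not depend on $s_k$. By Lemma 4.3, neither does $\alpha^{\ell'}Q_{ik}$. What remains is the sum in (5.1).

By (5.2), Lemma 4.4 applies in every configuration. Multiply its conclusion by $w(s)$ and sum over $s$. By (5.4), only the pair of marks survives on the left. Since $|h_{-1}h_0|\le1$ and $Q_{-1,0}\in\{0,1\}$, we obtain
$$
\alpha\sum_sw(s)\sum_{k\in\Sigma}h_k^2\le2\sum_sw(s).
$$
The ratio $w/\mu$ is a constant times $\alpha^{-1}$ or $\alpha^{-2}$. Hence, writing $\Sigma_y$ to show the dependence on $y$,
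$$
\mathbb E\Bigl[\sum_{k\in\Sigma_y}h_k^2\Bigr]\le\frac{2\kappa}{\alpha}. \tag{5.5}
$$

Now fix $k$. For each of its four ends, choose a point on the wire attached to that end, avoiding $x$ and the marks. Call these points $y_1,\dots,y_4$.

Suppose that $\gamma$ visits $k$, and erase the passages of $k$. One of the two arcs contains $x$. The other contains two of the points $y_r$. For each of these two points, the cuts at $x$ and $y_r$ sever both arcs, so $k\in\Sigma_{y_r}$. Therefore
$$
\mathbf 1\{\varphi_k\ne0\}\le\frac12\sum_{r=1}^4\mathbf 1\{k\in\Sigma_{y_r}\}.
$$
Together with (5.5), this gives
$$
\mathbb E\bigl[h_k^2\varphi_k^2\bigr]\le\max(1,\alpha^2)\cdot\frac{4\kappa}{\alpha}=4\kappa^2 ,
$$
which is (5.3).

*Step 3: the covariance.* Let $G_k=\mathbb E[F\mid s_j,\ j\ne k]$. Summing first over $s_k$, and using Lemma 4.1 and (5.1), we find $\mathbb E[G_kh_k\varphi_k]=0$. By (5.2),
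$$
\operatorname{Cov}(F,\chi)=\mathbb E[FD_0]=-\sum_{k=1}^n\mathbb E\bigl[(F-G_k)\,h_k\varphi_k\bigr].
$$
The Cauchy–Schwarz inequality and (5.3) now give
$$
|\operatorname{Cov}(F,\chi)|\le2\kappa\sum_{k=1}^n\mathcal E_k(F)^{1/2}\le2\kappa\bigl(n\,\mathcal E(F)\bigr)^{1/2}.\qquad∎
$$

A switch interacts with the rest of the network only through a connection event. This leads to the following bound.

**Lemma 5.2.** *For every network measure, every switch $u$ and every $F$,*
$$
\operatorname{Var}\bigl(\mathbb E[F\mid s_u]\bigr)\le8\kappa^4n\,\mathcal E(F).
$$

*Proof.* Write $s=(s_u,s')$. Let $\bar\mu$ be the law of $s'$ proportional to
$$\prod_{j\ne u}\nu_j(s_j)\cdot\alpha^{\#\{\text{loops avoiding }u\}},$$
and let $\bar{\mathbb E}$ be its expectation. This law does not involve $s_u$.

Fix a state $a$ with $\nu_u(a)>0$. Let $\mu_a$, $\mathbb E_a$ and $\mathcal E^a$ refer to the network measure conditioned on $s_u=a$. Choose a wire attached to each of the two passages of $u$, and let $\chi$ indicate that these wires lie on the same loop. There are $2-\chi$ loops through $u$, so
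$$
\frac{\bar\mu}{\mu_a}=\frac{1+(\alpha-1)\chi}{\mathbb E_a[1+(\alpha-1)\chi]}\le\kappa. \tag{5.6}
$$
The denominator is at least $\min(1,\alpha)$, and $|\alpha-1|/\min(1,\alpha)=\kappa-1$. Proposition 5.1 for $\mu_a$ therefore gives
$$
\bigl(\bar{\mathbb E}F(a,\cdot)-\mathbb E_aF\bigr)^2\le(\kappa-1)^2\operatorname{Cov}_{\mu_a}(F,\chi)^2\le4\kappa^4n\,\mathcal E^a(F). \tag{5.7}
$$

Let $G=\mathbb E[F\mid s']$ and $c=\bar{\mathbb E}G$. By Jensen's inequality and (5.6),
$$
\bigl(\bar{\mathbb E}F(a,\cdot)-c\bigr)^2\le\kappa\,\mathbb E_a(F-G)^2. \tag{5.8}
$$
Average (5.7) and (5.8) with the weights $\mu(s_u=a)$. The average of $\mathcal E^a(F)$ is $\sum_{k\ne u}\mathcal E_k(F)$, and the average of $\mathbb E_a(F-G)^2$ is $\mathcal E_u(F)$. Hence
$$
\begin{aligned}
\operatorname{Var}\bigl(\mathbb E[F\mid s_u]\bigr)&\le\sum_a\mu(s_u=a)\,(\mathbb E_aF-c)^2\\
&\le8\kappa^4n\sum_{k\ne u}\mathcal E_k(F)+2\kappa\,\mathcal E_u(F),
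\end{aligned}
$$
which is at most $8\kappa^4n\,\mathcal E(F)$. ∎

*Proof of Theorem 2.2.* We have
$$
\operatorname{Var}(F)=\sum_{u=1}^n\mathbb E\Bigl[\operatorname{Var}\bigl(\mathbb E[F\mid\mathcal F_u]\bigm|\mathcal F_{u-1}\bigr)\Bigr].
$$
Given $\mathcal F_{u-1}$, the law is a network measure, so Lemma 5.2 applies to it. The mean of its form $\mathcal E(F)$ is $\sum_{k\ge u}\mathcal E_k(F)$. Each of the $n$ terms is thus at most $8\kappa^4n\,\mathcal E(F)$. ∎

*Proof of Theorem 2.1(i).* We first write a uniform element of $W$ as a product of independent lazy transpositions. This construction is standard; see [3].

For a block $\{1,\dots,d\}$, let $g_d=t_1t_2\cdots t_{d-1}$. Here the $t_i$ are independent, and $t_i$ equals $(i,i+1)$ with probability $i/(i+1)$ and the identity otherwise. Then $g_d(d)$ is uniform. By induction, a product $g_dg_{d-1}\cdots g_2$ of independent factors is uniform on $S_d$. It uses $\binom d2$ letters.

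Combining the blocks, we obtain $\tau_1,\dots,\tau_n\in\mathcal T$ and independent bits $s_1,\dots,s_n$ such that
$$
\sigma(s)=\sigma_0\,\tau_1^{s_1}\cdots\tau_n^{s_n}
$$
is uniform on $\sigma_0W$.

Draw $N$ parallel lines, and place a switch for each $\tau_k$ on the two lines it involves. Its allowed states are straight and crossed, with the probabilities of the bit $s_k$. Close up the lines according to $\sigma_0$. The loops are the cycles of $\sigma(s)$. Cycles that meet no switch contribute a constant factor and may be discarded. Thus $\sigma(s)$ has law $\pi$ under the network measure.

Let $F(s)=f(\sigma(s))$, and put
$$\Gamma(f)=\sum_{\tau\in\mathcal T}\mathbb E_\pi\bigl(f(\sigma)-f(\sigma\tau)\bigr)^2.$$
Flipping $s_k$ multiplies $\sigma(s)$ on the right by a conjugate of $\tau_k$ under $W$, and this conjugate lies in $\mathcal T$. Hence $\mathcal E_k(F)\le\Gamma(f)/4$.

The Metropolis Dirichlet form satisfies $\mathcal D(f)\ge\Gamma(f)/(4\kappa n)$. So $\mathcal E(F)\le\kappa n^2\mathcal D(f)$, and Theorem 2.2 gives $t_{\rm rel}\le8\kappa^5n^4$.

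Finally, $|W|\le2^n$, and $\ell$ varies by at most $n$ on the coset. Thus $\pi(\sigma)\ge(2\kappa)^{-n}$, and (3.1) gives the mixing bound. ∎

*Proof of Corollary 2.3.* We use the medial loop representation [4], discarding isolated vertices. Thicken the vertices of $G$ to discs and its edges to bands.

Each band is a switch, whose ends are its four corners. The wires are the boundary arcs of the discs between consecutive bands. For an open edge, the passages run along the two free sides of the band. For a closed edge, they run along its two attached sides.

For a set $A$ of open edges, the loops are the boundary components of the surface formed by all the discs and the bands of $A$. Let $g(A)\in[0,g]$ be the total genus of this surface. Euler's formula gives
$$
\ell(A)=2k(A)+|A|-|V|-2g(A).
$$
Take $\alpha=\sqrt q$ and
$$\frac{\nu_e(\text{open})}{\nu_e(\text{closed})}=\frac{p_e}{\alpha(1-p_e)}.$$
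The network measure is then proportional to the random-cluster measure times $\alpha^{-2g(A)}$. Apply Theorem 2.2 and Lemma 3.1. ∎

## 6. Mixing time lower bound

This part follows from known results. Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion [8] proved that the free and wired critical random-cluster measures on $\mathbb Z^2$ differ for every real $q>4$. Gheissari and Lubetzky [10] proved that, whenever they differ, the critical heat-bath dynamics on the $L\times L$ torus has relaxation time at least $e^{cL}$ for large $L$, with $c=c(q)>0$.

*Proof of Theorem 2.1(ii).* Let $q=\alpha^2>4$, and take the medial network of the torus. It has $n=2L^2$ switches and $N=4L^2$ wires. At the critical value $p=\sqrt q/(1+\sqrt q)$, each $\nu_e$ is uniform on its two allowed states.

Orient the wires counterclockwise around their discs. Each switch then has two incoming and two outgoing wires, and its allowed states are the two bijections between them. A configuration defines a permutation $\sigma$ of the wires, taking each wire to its successor.

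These permutations form a coset $\sigma_0W$, whose blocks are the pairs of wires entering a common switch. The network measure on this coset is $\pi$.

By the proof of Corollary 2.3 and Lemma 3.1, the best constant in $\operatorname{Var}_\pi(f)\le C\mathcal E(f)$ is within a factor $\alpha^2$ of the one for the critical random-cluster measure. It is therefore exponentially large in $L$. On this coset,
$$
\mathcal E(f)=\frac{\alpha}{(1+\alpha)^2}\,\Gamma(f),\qquad\mathcal D(f)\le\frac{\Gamma(f)}{4n}.
$$
So the Metropolis relaxation time is also exponentially large in $L$. ∎

## Appendix: Approximate counting

*Proof of Corollary 2.4.* (a) We use the standard reduction of counting to sampling [17]. Let $a_k$ be a most likely state under $\nu_k$. Whatever the other states are, $s_k=a_k$ has conditional probability at least $1/(3\kappa)$. We have
$$
Z=\frac{\alpha^{\ell(a)}\nu(a)}{\mu(a)},\qquad \mu(a)=\prod_{k=1}^n\mu\bigl(s_k=a_k\bigm|s_j=a_j\text{ for }j<k\bigr).
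$$
Each factor is a marginal of a network measure in which $a$ has probability at least $(3\kappa)^{-n}$. By Theorem 2.2 and (3.1), the heat-bath chain started at $a$ samples that measure in polynomial time.

Estimating each factor to relative error $O(\varepsilon/n)$ gives $Z$ to relative error $\varepsilon$. The running time is polynomial in the input length, in $1/\varepsilon$ and also in $\kappa$.

(b) Apply the same procedure to the medial network. Its conditional probabilities are those of the random-cluster model, so they are rational even when $\sqrt q$ is not.

(c) We count circuits up to rotation and reversal. Let the graph be connected, with $m$ edges and even degrees $d_v$.

Replace each vertex $v$ by $d_v$ lines carrying the lazy transpositions from the proof of Theorem 2.1(i). Attach the half-edges of $v$ at one side, and join the lines in fixed pairs at the other side. Under $\nu$, this induces a uniform pairing of the half-edges at $v$, and creates no loop inside the replacement.

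Let $Z_j=\nu(\ell=j)$. The number of Eulerian circuits is then
$$Z_1\prod_v(d_v-1)!!.$$

The network is connected. Each of its $n$ switches has two allowed states, whose probabilities have ratio at most $2m$. A configuration with $j\ge2$ loops has a switch lying on two different loops, and flipping that switch leaves $j-1$ loops. Each configuration arises in this way at most $n$ times, so
$$Z_j\le2mn\,Z_{j-1}.$$

Take $\alpha=1/(4mn)$. Then $\sum_{j\ge2}\alpha^jZ_j\le\alpha Z_1$, so $\mu(\ell=1)\ge1/2$. Since $\kappa=4mn$ is polynomial in the input size, part (a) and sampling let us estimate both factors in
$$Z_1=\alpha^{-1}Z\cdot\mu(\ell=1).\qquad∎$$
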